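\documentclass[11pt,a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Polynomial mixing of the Ising model with plus boundary\\ via a sliding polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Below the critical temperature, Glauber dynamics for the Ising model on an $L\times L$ box is exponentially slow under free boundary conditions. Under all-plus boundary conditions it has long been conjectured to mix in polynomial time, and the best previous bound is $L^{O(\log L)}$. We prove a polynomial bound at every temperature below the critical one, for boxes and for arbitrary finite subsets of $\Z^2$. It follows that autocorrelations in the plus phase decay at least as fast as a stretched exponential.

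The proof designs a move on polymers and compares it to Glauber dynamics. We show that an interface on a twisted cylinder can be translated by polynomially many updates of logarithmic width, so that it diffuses in polynomial time. As it slides across the box, it erases any droplet of the minus phase.
\end{abstract}

\section{Introduction}

The Ising model places a spin $\sigma(v)\in\{-1,+1\}$ at each site $v$ of a finite set $\Lambda\subset\Z^2$. Given an inverse temperature $\beta>0$ and a boundary condition $\eta$, which fixes the spins off $\Lambda$, its Gibbs distribution is
\[
\mu_\Lambda^\eta(\sigma)\propto\exp\Big(\beta\sum_{uv}\sigma(u)\sigma(v)\Big),
\]
where the sum is over the edges with at least one endpoint in $\Lambda$. We write $\mu_\Lambda^+$ and $\mu_\Lambda^-$ when $\eta$ is constant. The model has a phase transition at $\beta_c=\frac12\log(1+\sqrt2)$.

The usual way to sample from $\mu_\Lambda^\eta$, and the usual model of its approach to equilibrium, is \emph{Glauber dynamics}. Each site of $\Lambda$ has a Poisson clock of rate $1$. When the clock rings, the spin is resampled from its conditional distribution given its neighbors. The mixing time $\Tmix(\eps)$ is the first time at which the chain is within total variation distance $\eps$ of $\mu_\Lambda^\eta$ from every initial state.

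On an $L\times L$ box, the mixing time is $O(\log L)$ for $\beta<\beta_c$~\cite{MOS} and polynomial in $L$ at $\beta=\beta_c$~\cite{LS}, whatever the boundary condition. For $\beta>\beta_c$ and free boundary it is $e^{\Theta(L)}$, because of the bottleneck between the two phases~\cite{Mar,CGMS}. A plus boundary removes this bottleneck. A droplet of the minus phase should then shrink by curvature and vanish in time of order $L^2$, as predicted by Lifshitz~\cite{Lif}. Proving any polynomial bound is a well-known problem, and it appears in the list of open questions of Levin, Peres and Wilmer~\cite{LPW}.

For large $\beta$, Martinelli~\cite{Mar} proved the upper bound $\exp(L^{1/2+o(1)})$, and Martinelli and Toninelli~\cite{MT} improved it to $\exp(L^{o(1)})$. Lubetzky, Martinelli, Sly and Toninelli~\cite{LMST} obtained $L^{O(\log L)}$ for all $\beta>\beta_c$, which to our knowledge has remained the best bound. Polynomial bounds are known when $\beta$ grows with $L$~\cite{CMST}, and for the solid-on-solid approximation to an interface~\cite{MS}. In the other direction, Bodineau and Martinelli~\cite{BM} showed that the relaxation time is at least of order $L$, up to logarithmic factors.

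\subsection{Mixing with plus boundary conditions}

Our main result is a polynomial bound throughout the low-temperature regime. It holds for domains of any shape.

\begin{restatable}{theorem}{thmMain}\label{thmMain}
For every $\beta>\beta_c$ there is a constant $C$ such that, for every $\Lambda\subset\Z^2$ with $n\geq2$ sites and every $\eps\in(0,1/2]$, Glauber dynamics for $\mu_\Lambda^+$ has $\Tmix(\eps)\le n^{C}\log(1/\eps)$.
\end{restatable}

In particular, the spectral gap is at least $n^{-C}$. Together with~\cite{MOS,LS}, the theorem answers the question in~\cite{LPW}.

\begin{corollary}
For every $\beta>0$, Glauber dynamics on the $L\times L$ box with plus boundary conditions mixes in time polynomial in $L$.
\end{corollary}

\subsection{An application in infinite volume}

Let $\mu^+$ be the plus phase, the limit of $\mu_\Lambda^+$ as $\Lambda$ increases to $\Z^2$. Let $(\sigma_t)$ be Glauber dynamics on all of $\Z^2$, started from $\mu^+$, and let $\rho(t)=\operatorname{Cov}(\sigma_0(o),\sigma_t(o))$, where $o$ is the origin. Fisher and Huse~\cite{FH} predicted that $\rho(t)$ decays as the stretched exponential $\exp(-\Theta(\sqrt t))$. The result of~\cite{LMST} gives an upper bound of the form $\exp(-e^{c\sqrt{\log t}})$. We obtain a stretched exponential, though not with the predicted exponent.

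\begin{restatable}{theorem}{thmAuto}\label{thmAuto}
For every $\beta>\beta_c$ there are constants $c,C>0$ such that $\rho(t)\le C\exp(-t^{c})$ for all $t\ge0$.
\end{restatable}

\subsection{Comparison to polymer dynamics}

A related approach appears in the work of Chen, Galanis, Goldberg, Perkins, Stewart and Vigoda~\cite{CGGPSV}. They describe a low-temperature configuration by its \emph{polymers}, the connected pieces of its deviation from a ground state, and analyze a chain that adds or removes a whole polymer in one move. They then pass back to single-spin updates by Markov chain comparison~\cite[Section 5]{CGGPSV}. The comparison loses a factor exponential in the size of the largest polymer. It therefore gives polynomial mixing for Glauber dynamics restricted to configurations whose polymers have logarithmic size.

We cannot make that restriction, since the all-minus state has a polymer of size of order $L$. Like them, we use two steps, a move on polymers followed by a comparison, but we translate the long polymer instead of removing it.
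\begin{enumerate}
\item We place $\Lambda$ inside a cylinder whose boundary conditions force one long polymer, the interface, and leave it free to slide. Translation preserves the Gibbs distribution exactly.
\item We translate the interface by passing a kink along it. Once the small polymers are summed out, the kink changes the weight by only a polynomial factor. Each step of the kink is an update of a box of logarithmic side, which Glauber dynamics can carry out in polynomial time. Hence the interface travels around the cylinder in polynomial time.
\item When the interface passes over $\Lambda$, the phase there changes from minus to plus. The dynamics with plus boundary lies above the dynamics on the cylinder, so by then it has lost its droplet.
\end{enumerate}
Unlike~\cite{MT,LMST}, we never equilibrate an interface between pinned endpoints. This avoids their recursion over scales, which is the source of the $\log L$ in the exponent.

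Several tools are borrowed. Lemma~\ref{lemBlock} goes back to Martinelli~\cite{Mar}, and censoring was first applied to this problem in~\cite{MT}. The first part of Lemma~\ref{lemRelax} follows the argument of Gheissari and Sinclair~\cite{GS}. Inequality~\eqref{eqBK} belongs to the random-line representation of Pfister and Velenik~\cite{PV}. Poincar\'e inequalities with an additive error, of which Lemma~\ref{lemTranslate} is a variant, are used for sampling in~\cite{HMRW,GSt}.

Our exponent depends on $\beta$ and is far from the predicted one. The argument uses planar duality, so it does not apply in higher dimensions. It also does not cover the random boundary conditions treated in~\cite{MT,LMST}.

\section{Polymer models and the plus phase}

From now on we fix $\beta>\beta_c$ and set $\lam=e^{-2\beta}<\sqrt2-1$. The letters $c,C$ denote positive constants that depend only on $\beta$ and may change from line to line. Distances are measured in the $\ell^\infty$ metric, and $B_r(v)$ is the ball of radius $r$ around $v$.

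\subsection{The polymer model}

A \emph{lattice graph} is a finite subgraph of $\Z^2$ or of a cylinder $\{0,\dots,N\}\times(\Z/N^2\Z)$ with $N\ge3$. For an edge set $F$ in a lattice graph $H$, let $V(F)$ be the set of its endpoints and $\partial F$ the set of its vertices of odd degree. We write $H-W$ for the graph obtained by deleting a set $W$ of vertices or edges.

A \emph{polymer} is a nonempty connected edge set $\gamma$ with $\partial\gamma=\emptyset$. Its weight is $\lam^{|\gamma|}$, and two polymers are compatible if they share no vertex. Compatible families of polymers are thus the same as \emph{even} edge sets, those with $\partial F=\emptyset$. Define
\[
Z_H=\sum_{\partial F=\emptyset}\lam^{|F|},\qquad
Z_H(a,b)=\sum_{\partial F=\{a\}\triangle\{b\}}\lam^{|F|},\qquad
\tau_H(a,b)=\frac{Z_H(a,b)}{Z_H},
\]
and let $\ell_H(F)=\lam^{|F|}/Z_H$ be the Gibbs distribution on even sets. If $B$ is a box and $\sigma\sim\mu_B^+$, then the duals of the edges with disagreeing spins have law $\ell_H$, where $H$ is the dual box.

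Near $\beta_c$ the polymer weights do not decay fast enough for a direct expansion, so we use the random-cluster measure. For $\omega\subseteq E(H)$ with $k(\omega)$ components, counting isolated vertices, let
\[
\phi_H(\omega)\propto p^{|\omega|}(1-p)^{|E(H)\setminus\omega|}\,2^{k(\omega)},\qquad p=\frac{2\lam}{1+\lam}.
\]
Edges in $\omega$ are called open. We need three known facts.

\begin{enumerate}[(F1)]
\item The measure $\phi_H$ satisfies the FKG lattice condition, and $\tau_H(a,b)=\phi_H(a\leftrightarrow b)$; see~\cite{Gri}. Hence $\tau_H$ is increasing in $H$, $\tau_H(a,a'')\ge\tau_H(a,a')\tau_H(a',a'')$, and $\tau_H(a,b)\ge\lam$ when $ab$ is an edge of $H$.
\item If $\omega\sim\phi_H$, then a uniformly random even subset of $\omega$ has law $\ell_H$~\cite{GJ}.
\item For every lattice graph $H$ and vertex $a$, the $\phi_H$-probability that $a$ is connected to a vertex at distance at least $r$ is at most $Ce^{-cr}$.
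\end{enumerate}
For (F3), note that $p$ is below the critical value $2-\sqrt2$. The bound then holds for the wired measure on a box of $\Z^2$ centered at $a$~\cite[Theorem 1.2]{DRT}. It extends to $H$ by comparison between boundary conditions, since the ball of radius $r/2$ embeds in $\Z^2$ whenever some vertex is at distance $r$ from $a$.

The next lemma says that deleting vertices has only a local effect.

\begin{lemma}\label{lemLocal}
Let $H$ be a lattice graph and $W\subseteq V(H)$.
\begin{enumerate}[(a)]
\item For $r\geq1$, we can couple $F\sim\ell_H$ and $F'\sim\ell_{H-W}$ so that, with probability at least $1-C|W|e^{-cr}$, every vertex of $V(F\triangle F')$ is within distance $r$ of $W$.
\item $Z_{H-W}\le Z_H\le2^{4|W|}Z_{H-W}$.
\item If $U\subseteq V(H)$ is at distance at least $2$ from $W$, then
\[
\Big|\log\frac{Z_H\,Z_{H-U-W}}{Z_{H-U}\,Z_{H-W}}\Big|\le C\sum_{a\in U}e^{-c\dist(a,W)}.
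\]
\end{enumerate}
\end{lemma}

\begin{proof}
The measure $\phi_{H-W}$ is $\phi_H$ conditioned on all edges at $W$ being closed. We build $\omega\sim\phi_H$ and $\omega'\sim\phi_{H-W}$ one edge at a time. At each step we choose an unrevealed edge with an endpoint that is in $W$ or is joined to $W$ by revealed edges of $\omega$. By (F1), we can reveal it in both configurations while keeping $\omega'\subseteq\omega$.

The process stops when it has found the set $\cK$ of vertices joined to $W$ in $\omega$. The edges leaving $\cK$ are closed in both configurations. Both therefore have conditional law $\phi_{H-\cK}$ on $H-\cK$, and we take them to be equal there. A uniformly random even subset can be chosen independently on $\cK$ and on its complement, and we make the same choice on the complement. Part (a) now follows from (F2) and (F3).

For an edge $e$ of $H$, separating the even sets that contain $e$ from the others gives
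\begin{equation}\label{eqEdge}
Z_H=Z_{H-e}\big(1+\lam\tau_{H-e}(e)\big),
\end{equation}
where $\tau(e)$ is evaluated at the two endpoints of $e$. This proves (b).

For (c), let $e_1,\dots,e_m$ be the edges at $U$ and let $H_i=H-\{e_1,\dots,e_i\}$. By~\eqref{eqEdge}, the logarithm in (c) equals
\[
\sum_{i=1}^m\Big[\log\big(1+\lam\tau_{H_i}(e_i)\big)-\log\big(1+\lam\tau_{H_i-W}(e_i)\big)\Big].
\]
Apply the coupling above to $H_i$. Unless an endpoint of $e_i$ lies in $\cK$, the two endpoints are connected in $\omega$ exactly when they are connected in $\omega'$. By (F1) and (F3), the $i$th term is at most $Ce^{-c\dist(e_i,W)}$ in absolute value.
\end{proof}

\subsection{Relaxation within the plus phase}

We will use the monotonicity of the Ising model freely. The measure $\mu_S^\eta$ is stochastically increasing in $\eta$, and $\mu_S^+$ is decreasing in $S$. Chains that use the same clocks and the same uniform variables preserve the order of their initial states and boundary conditions. We call this the \emph{monotone coupling}.

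For a distribution $\mu$ and a set $Q$ of sites, $\Var_Qf$ denotes the conditional variance of $f$ given the spins off $Q$. The Dirichlet form of Glauber dynamics is $\sum_v\mu(\Var_vf)$. We recall two standard results.

\begin{lemma}[\cite{Mar,BKMP}]\label{lemBlock}
If $Q$ is contained in a square of side $r\geq 1$ and $\mu=\mu_Q^\eta$ for any $\eta$, then $\Var_\mu f\le e^{Cr}\sum_{v\in Q}\mu(\Var_vf)$ for all $f$. Consequently, $\Tmix(\eps)\le e^{Cr}\log(1/\eps)$ for $\eps\le1/2$.
\end{lemma}

The proof uses the canonical paths that change spins in lexicographic order. At most $r+1$ edges join the processed sites of $Q$ to the unprocessed ones, so the congestion is $e^{O(r)}$.

\begin{lemma}[Censoring inequality~\cite{PW}]\label{lemCensor}
Suppose that the initial law of Glauber dynamics for $\mu_\Lambda^+$ has a non-increasing density with respect to $\mu_\Lambda^+$. Then, for all $Q\subseteq\Lambda$ and $t\geq0$, the law at time $t$ stochastically dominates the law obtained when all updates off $Q$ are suppressed.
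\end{lemma}

Next we show that the plus phase screens a site from distant spins.

\begin{lemma}\label{lemScreen}
Let $S\subset\Z^2$ be finite, $v\in S$, $r\ge1$ and $Q=S\cap B_r(v)$. Let $\xi$ be a random configuration that equals $+1$ off $S$ and stochastically dominates $\mu_B^+$ for some box $B\supseteq S$. Suppose that, given its values off $Q$, it has law $\mu_Q^\xi$. Then
\[
\E[\xi(v)]\ge\mu_Q^+(\sigma(v))-Ce^{-cr}.
\]
In particular, this holds for $\xi\sim\mu_S^+$.
\end{lemma}

\begin{proof}
Remove from $Q$ every site that lies on, or is adjacent to, a path of minus spins that reaches $\Z^2\setminus Q$. Call the remaining set $Q'$. The event $\{Q'=A\}$ is determined by the spins off $A$, and all outer neighbors of $Q'$ are plus. Given $Q'$, the law of $\xi$ on $Q'$ is therefore $\mu_{Q'}^+$, which dominates $\mu_Q^+$. Hence
\[
\E[\xi(v)]\ge\mu_Q^+(\sigma(v))-2\Pr(v\notin Q').
\]

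If $v\notin Q'$, then a path of minus spins leads from $B_1(v)$ to the complement of $B_r(v)$, since $\xi$ is plus off $S$. This event is decreasing, so we may bound its probability under $\mu_B^+$. The outer boundary of the minus cluster of the path is part of a polymer. This polymer has some diameter $d\ge r-1$ and has a vertex within distance $d+2$ of $v$. By (F2) and (F3), the probability is at most $\sum_{d\ge r-1}C(d+3)^2e^{-cd/2}\le Ce^{-c'r}$.
\end{proof}

For the rest of the paper, except in Section~\ref{secAuto}, $L$ is a large integer and
\[
\Lambda\subseteq\{2L+1,\dots,3L\}^2,\qquad B=\{L+1,\dots,4L\}^2.
\]
All $o(1)$ terms refer to $L\to\infty$ and are uniform in $\Lambda$. Let $\nu^\pm$ be the marginal of $\mu_B^\pm$ on $\Lambda$. Let $X_t^\xi$ be Glauber dynamics for $\mu_\Lambda^+$ started from $\xi$, with all initial states run under the monotone coupling. The chains $X_t^+$ and $X_t^-$ start from the two constant states.

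\begin{lemma}\label{lemRelax}
There is a constant $C$ such that the following hold for all $t\ge L^C$.
\begin{enumerate}[(a)]
\item Glauber dynamics for $\mu_B^-$, started from all-minus, is within total variation distance $o(1)$ of $\mu_B^-$ at time $t$.
\item If $\xi\sim\nu^+$, then $\Pr(X_t^\xi\ne X_t^+)=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r=O(\log L)$ large enough that the error in Lemma~\ref{lemScreen} is at most $L^{-3}$. By Lemma~\ref{lemBlock}, we can choose $C$ so that Glauber dynamics on any subset of a ball of radius $r$ is within $L^{-3}$ of equilibrium after time $L^C$.

Let $S$ be $\Lambda$ or $B$, and let $Y_t$ be Glauber dynamics for $\mu_S^+$ started from all-plus. For $v\in S$, this chain lies below the chain on $Q=S\cap B_r(v)$ with plus boundary and all-plus start. By Lemma~\ref{lemScreen},
\begin{equation}\label{eqUpper}
\E[Y_t(v)]\le\mu_Q^+(\sigma(v))+2L^{-3}\le\mu_S^+(\sigma(v))+3L^{-3}.
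\end{equation}
Take $S=B$ and couple $Y_t$ monotonically with a stationary chain. Summing~\eqref{eqUpper} over $v$ shows that they differ with probability $O(1/L)$. Reversing all spins gives (a).

For (b), the density of $\nu^+$ with respect to $\mu_\Lambda^+$ is a positive combination of the functions $\exp\big(\beta\sum\sigma(u)(\eta(u')-1)\big)$. Here $\eta$ ranges over boundary conditions and the sum is over edges $uu'$ with $u\in\Lambda$ and $u'\notin\Lambda$. Each of these functions is non-increasing, so Lemma~\ref{lemCensor} applies.

Fix $v\in\Lambda$ and suppress all updates off $Q=\Lambda\cap B_r(v)$. We obtain $\E[X_t^\xi(v)]\ge\E[\xi'(v)]-2L^{-3}$, where $\xi'$ is formed from $\xi$ by putting plus spins off $\Lambda$ and then resampling $Q$. The configuration $\xi'$ dominates $\mu_B^+$, because resampling $Q$ is monotone and preserves $\mu_B^+$. Lemma~\ref{lemScreen} gives
\[
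\E[X_t^\xi(v)]\ge\mu_Q^+(\sigma(v))-3L^{-3}\ge\mu_\Lambda^+(\sigma(v))-3L^{-3}.
\]
Since $X_t^\xi\le X_t^+$, this and~\eqref{eqUpper} with $S=\Lambda$ give $\Pr(X_t^\xi\ne X_t^+)=O(1/L)$.
\end{proof}

\section{The sliding polymer}

In this section we define a Markov chain on a cylinder containing $B$ and show that its interface moves around the cylinder in polynomial time. Set
\[
N=5L,\qquad M=N^2,\qquad R=\lceil K\log N\rceil,
\]
where $K=K(\beta)$ is a constant large enough for Lemmas~\ref{lemRegular} and~\ref{lemStep}.

\subsection{The Markov chain on the cylinder}

The \emph{sites} are the points of $\{0,\dots,N+1\}\times\Z$. Columns $0$ and $N+1$ are the left and right \emph{walls}. Let $\Omega$ be the set of spin configurations $\sigma$ such that
\[
\sigma(x,y+M)=-\sigma(x,y)\quad\text{for all }x,y,
\]
and such that each wall has exactly one sign change among any $M$ consecutive edges. The positions of these sign changes are not fixed. We identify sites that differ by a multiple of $(0,M)$, so changing a spin also changes all of its translates.

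Label each unit square by its lower left corner. The squares are then the vertices of the lattice graph
\[
G=\{0,\dots,N\}\times(\Z/M\Z).
\]
Every edge between sites, except those within a wall, is crossed by an edge of $G$. The \emph{contour set} $F(\sigma)$ consists of the edges of $G$ that separate opposite spins.

The spin changes an even number of times around each square. Hence $\partial F(\sigma)=\{u,v\}$, where $u$ in column $0$ and $v$ in column $N$ are the squares next to the sign changes of the two walls. Conversely, each edge set with such a boundary is the contour set of exactly two configurations $\pm\sigma\in\Omega$, and these are distinguished by their left walls. The Ising measure on $\Omega$ is
\begin{equation}\label{eqPi}
\pi(\sigma)=\frac{\lam^{|F(\sigma)|}}{\cZ},\qquad \cZ=2Z_G\sum_{u,v}\tau_G(u,v),
\end{equation}
where $u$ ranges over column $0$ and $v$ over column $N$.

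Let $T$ be translation by $(0,1)$, acting on configurations and on $G$. It preserves $\pi$, and $T^M\sigma=-\sigma$.

\begin{definition}
The \emph{interface} of $\sigma$ is the pair $I=(\Gamma,w)$, where $\Gamma$ is the component of $F(\sigma)$ containing $u$ and $v$, and $w$ is the restriction of $\sigma$ to the left wall. It is \emph{regular} if, in every column of $G$, the vertices of $\Gamma$ lie in a vertical segment of $R$ vertices.
\end{definition}

Regularity is invariant under $T$. Given $I$, the rest of the contour set is a polymer configuration with law $\ell_{G-V(\Gamma)}$, and
\begin{equation}\label{eqPiI}
\pi(I)=\lam^{|\Gamma|}Z_{G-V(\Gamma)}/\cZ.
\end{equation}

A \emph{block} is the set of sites within distance $3R+1$ of some site. There are $O(N^3)$ blocks. We consider the following continuous-time chain on $\Omega$.

\medskip
\textbf{Cylinder dynamics}
\begin{enumerate}
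\item At rate $1$, each site outside the walls is resampled from $\pi$ given all other spins.
\item At rate $1$, each block that meets a wall is resampled from $\pi$ given the spins off the block.
\end{enumerate}

This chain is reversible with respect to $\pi$ and commutes with $\sigma\mapsto-\sigma$. The updates of the second kind allow the ends of the interface to move. They do not reach $\Lambda$, so the spins in $\Lambda$ follow the usual Glauber rule. The Dirichlet form is
\[
\cE(f)=\sum_{v\text{ off the walls}}\pi(\Var_vf)+\sum_{Q\text{ meeting a wall}}\pi(\Var_Qf).
\]
Applying Lemma~\ref{lemBlock} to the blocks that avoid the walls, we obtain
\begin{equation}\label{eqBlocks}
\sum_{\text{all blocks }Q}\pi(\Var_Qf)\le N^C\cE(f).
\end{equation}

The main result of this section says that the chain forgets which side of the interface is plus.

\begin{restatable}{theorem}{thmSlide}\label{thmSlide}
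Let $g:\Omega\to[-1,1]$ depend only on the interface, vanish when the interface is not regular, and satisfy $g(-\sigma)=-g(\sigma)$. If $(\sigma_t)$ is the stationary cylinder dynamics, then
\[
\big|\E[g(\sigma_0)g(\sigma_t)]\big|^2\le N^C/t+CN^{-2}.
\]
\end{restatable}

\subsection{Most interfaces are regular}

\begin{lemma}\label{lemRegular}
If $K$ is large enough, the interface is regular with $\pi$-probability $1-O(1/N)$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_G$, and fix an order on the edges at each vertex. Given $F$ with $\partial F=\{u,v\}$, we trace a trail $\gamma\subseteq F$ from $u$ as follows. At the current vertex, examine the edges not yet examined, in order, until one is found in $F$, and cross that edge. Stop on reaching $v$. By parity, the procedure cannot get stuck earlier.

For an initial segment $\alpha$ of the trail, let $[\alpha]$ be the set of edges examined while tracing it. This set is determined by $\alpha$, and the trail begins with $\alpha$ exactly when $F\cap[\alpha]=\alpha$. We claim that, for distinct vertices $a$ and $b$,
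\begin{equation}\label{eqBK}
\sum_{\substack{\partial F=\{u,v\}:\\ \gamma\text{ visits $a$ and later }b}}\lam^{|F|}\le Z_G\,\tau(u,a)\,\tau(a,b)\,\tau(b,v).
\end{equation}

Let $\alpha$ be the trail up to its first visit to $a$, and let $\alpha'$ be its continuation up to the next visit to $b$. By (F1), the left side of~\eqref{eqBK} is
\[
\sum_{\alpha,\alpha'}\lam^{|\alpha|+|\alpha'|}Z_{G-[\alpha\alpha']}(b,v)\le\tau(b,v)\sum_{\alpha}\lam^{|\alpha|}\sum_{\alpha'}\lam^{|\alpha'|}Z_{G-[\alpha\alpha']}.
\]
Fix $\alpha$. The union of $\alpha'$ and an even subset of $G-[\alpha\alpha']$ is a subset of $G-[\alpha]$ with boundary $\{a,b\}$. We can recover $\alpha'$ from this union by resuming the procedure at $a$. The inner sum is therefore at most $Z_{G-[\alpha]}(a,b)\le\tau(a,b)Z_{G-[\alpha]}$. In the same way, $\sum_\alpha\lam^{|\alpha|}Z_{G-[\alpha]}\le Z_G(u,a)$. This proves~\eqref{eqBK}.

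Write $a=(a_1,a_2)$ and $b=(b_1,b_2)$. Let $b'$ and $v'$ be the translates of $b$ and $v$ by $(0,a_2-b_2)$, so that $b'$ is in the same row as $a$. By (F1) and translation invariance,
\[
\tau(u,v')\ge\tau(u,a)\,\tau(a,b')\,\tau(b',v')\ge\lam^{|a_1-b_1|}\,\tau(u,a)\,\tau(b,v).
\]
The map $v\mapsto v'$ is a bijection of column $N$. Summing~\eqref{eqBK} over $u,v$ and using~\eqref{eqPi} and (F3), we get
\begin{equation}\label{eqTwoPoints}
\pi(\gamma\text{ visits $a$ and later }b)\le\lam^{-|a_1-b_1|}\tau(a,b)\le C\lam^{-|a_1-b_1|}e^{-c\dist(a,b)}.
\end{equation}

Given $\gamma$, the set $F\setminus\gamma$ has law $\ell_{G-[\gamma]}$. By (F2) and (F3), there is $r=O(\log N)$, not depending on $K$, such that all of its polymers have diameter at most $r$ with probability $1-O(1/N)$. In that case every vertex of $\Gamma$ is within distance $r$ of $\gamma$.

If moreover $\Gamma$ is not regular, then it has two vertices in one column at distance at least $R/2-1$. So $\gamma$ visits vertices $a,b$ with $|a_1-b_1|\le2r$ and $\dist(a,b)\ge R/2-1-2r$. There are $O(N^6)$ such pairs. For large $K$, a union bound using~\eqref{eqTwoPoints} shows that this has probability $O(1/N)$.
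\end{proof}

\subsection{Passing a kink along the interface}

Fix a regular interface $I=(\Gamma,w)$ with endpoints $u,v$. We interpolate between $\pi(\cdot\mid I)$ and $\pi(\cdot\mid TI)$ by translating $\Gamma$ one column at a time.

For $0\le x\le N$, let $\Gamma^{\le x}$ be the set of edges of $\Gamma$ with both endpoints in columns $0,\dots,x$, and let $\Gamma^{>x}=\Gamma\setminus\Gamma^{\le x}$. Let $D_x$ be the set of vertices in column $x$ from which an edge of $\Gamma$ leads to column $x+1$. Define
\[
J_x=\big\{\{d,Td\}:d\in D_x\big\},\qquad\Gamma_x=\big(T\Gamma^{\le x}\,\triangle\,J_x\big)\cup\Gamma^{>x}.
\]
Thus the left part of $\Gamma$ is moved up by one unit, and the vertical edges $J_x$ repair the parity along the cut. Indeed, for $x<N$ the sets $T\Gamma^{\le x}$, $J_x$ and $\Gamma^{>x}$ have boundaries $\{Tu\}\triangle TD_x$, $D_x\triangle TD_x$ and $D_x\triangle\{v\}$, respectively. So $\partial\Gamma_x=\{Tu,v\}$. For $x=N$ we have $\Gamma_N=T\Gamma$.

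By regularity, we can choose a vertical segment $S_x$ of $R+1$ vertices in column $x$ that contains all vertices of $\Gamma$ and $T\Gamma$ in that column. Let $U_x^-$ and $U_x^+$ be the sets of vertices of $\Gamma$ strictly to the left and strictly to the right of column $x$, and let
\[
U_x=V(\Gamma_x)\cup S_x=TU_x^-\cup S_x\cup U_x^+.
\]
Define $\nu_{I,x}$ to be the law of the configuration with left wall $Tw$ and contour set $\Gamma_x\cup F'$, where $F'\sim\ell_{G-U_x}$.

At the two ends, set $\nu_{I,-1}=\pi(\cdot\mid I)$ and $\nu_{I,N+1}=\pi(\cdot\mid TI)$. Their contour sets have the same form, with
\[
\Gamma_{-1}=\Gamma,\quad U_{-1}=V(\Gamma),\qquad\Gamma_{N+1}=T\Gamma,\quad U_{N+1}=V(T\Gamma).
\]
We also set $S_{-1}=S_{N+1}=\emptyset$.

We first show that the intermediate distributions have polynomial congestion.

\begin{lemma}\label{lemCongestion}
For all $-1\le x\le N+1$ and $\sigma\in\Omega$, we have
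\[
\sum_{I\text{ regular}}\pi(I)\,\nu_{I,x}(\sigma)\le N^C\pi(\sigma).
\]
\end{lemma}

\begin{proof}
The cases $x=-1$ and $x=N+1$ are immediate, since $\pi(TI)=\pi(I)$. Let $0\le x\le N$, and suppose that $\nu_{I,x}(\sigma)>0$.

Every edge of $\Gamma$ is joined to column $x$ by a path in $\Gamma$. If we stop this path when it first meets column $x$, then the path or its translate survives in $\Gamma_x$. Hence every component of $\Gamma_x$ meets $S_x$. Since $F'$ avoids $U_x$, it follows that $\Gamma_x$ is the union of the components of $F(\sigma)$ that meet $S_x$.

From $\Gamma_x$ we recover $\Gamma^{>x}$, then $J_x$, and then $\Gamma^{\le x}$. The left wall of $\sigma$ determines $w$. So $I$ is determined by $\sigma$ and $S_x$, and the sum has at most $M$ nonzero terms.

For each such term,~\eqref{eqPi} and~\eqref{eqPiI} give
\[
\frac{\pi(I)\,\nu_{I,x}(\sigma)}{\pi(\sigma)}=\lam^{|\Gamma|-|\Gamma_x|}\,\frac{Z_{G-V(\Gamma)}}{Z_{G-U_x}}\le\lam^{-R}\,2^{4(R+1)}\,\frac{Z_{G-U_x^--U_x^+}}{Z_{G-TU_x^--U_x^+}},
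\]
where we used $|J_x|\le R$ and Lemma~\ref{lemLocal}(b).

Each of $U_x^-$ and $TU_x^-$ has at most $R$ vertices in each column, and a vertex in column $x-j$ is at distance more than $j$ from $U_x^+$. By Lemma~\ref{lemLocal}(c), for $U$ equal to either of these two sets,
\[
\log Z_{G-U-U_x^+}=\log Z_{G-U}+\log Z_{G-U_x^+}-\log Z_G+O(R).
\]
Since $T$ is an automorphism of $G$, we have $Z_{G-U_x^-}=Z_{G-TU_x^-}$. Each term is therefore at most $e^{O(R)}\pi(\sigma)\le N^C\pi(\sigma)$.
\end{proof}

The identity in the last step is where the translation invariance of the lattice matters. The set $U_x^-$ is macroscopic, yet moving it leaves its free energy exactly unchanged.

We next show that each step of the kink is local.

\begin{lemma}\label{lemStep}
Let $K$ be large enough. For every regular $I$ and $0\le x\le N+1$, we can couple $\sigma\sim\nu_{I,x-1}$ and $\sigma'\sim\nu_{I,x}$ so that they agree off a single block with probability at least $1-N^{-8}$.
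\end{lemma}

\begin{proof}
Let $W=S_{x-1}\cup S_x$. When both segments are nonempty they share a row, because $\Gamma$ has an edge between their columns. So $W$ has diameter at most $2R$. By construction, every edge of $\Gamma_{x-1}\triangle\Gamma_x$ has both endpoints in $W$, and $U_{x-1}\setminus W=U_x\setminus W$.

The graphs $G-U_{x-1}$ and $G-U_x$ thus become equal when $W$ is deleted. Apply Lemma~\ref{lemLocal}(a) to each of them with $r=R$, and join the two couplings along their common marginal. With probability at least $1-CRe^{-cR}\ge1-N^{-8}$, every vertex of $V(F(\sigma)\triangle F(\sigma'))$ is within distance $3R$ of a fixed square $z\in W$. Assume that this happens.

Let $Q$ be the block centered at the lower left corner of $z$. If the sign change of a wall moves in this step, it moves between two squares of $W$. Consequently, the product $\sigma\sigma'$ takes equal values on any two adjacent sites off $Q$. This product is periodic, and the complement of $Q$ in the cylinder is connected, so the product is constant off $Q$. The left walls of $\sigma$ and $\sigma'$ differ in at most one site per period, so the constant is $+1$.
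\end{proof}

Together, the last two lemmas compare the translation of the interface with the cylinder dynamics.

\begin{lemma}\label{lemTranslate}
Let $f:\Omega\to[-1,1]$, and write $\bar f(I)=\pi(f\mid I)$. Then
\[
\sum_{I\text{ regular}}\pi(I)\big(\bar f(I)-\bar f(TI)\big)^2\le N^C\cE(f)+CN^{-6}.
\]
\end{lemma}

\begin{proof}
For a block $Q$, let $f_Q$ be the conditional expectation of $f$ under $\pi$ given the spins off $Q$. Let $h=\sum_Q(f-f_Q)^2$. By~\eqref{eqBlocks}, $\pi(h)\le N^C\cE(f)$.

If $\sigma$ and $\sigma'$ agree off $Q$, then $f_Q(\sigma)=f_Q(\sigma')$, and so $(f(\sigma)-f(\sigma'))^2\le2h(\sigma)+2h(\sigma')$. Lemma~\ref{lemStep} and Jensen's inequality give
\[
\big(\nu_{I,x-1}(f)-\nu_{I,x}(f)\big)^2\le2\nu_{I,x-1}(h)+2\nu_{I,x}(h)+4N^{-8}.
\]
The difference $\bar f(I)-\bar f(TI)$ is the sum of the $N+2$ differences $\nu_{I,x-1}(f)-\nu_{I,x}(f)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lemCongestion}, the sum in the statement is at most
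\[
(N+2)^2\big(4N^C\pi(h)+4N^{-8}\big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thmSlide}}

\thmSlide*

\begin{proof}
Let $f(\sigma)=\E[g(\sigma_t)\mid\sigma_0=\sigma]$. Then $|f|\le1$ and $f(-\sigma)=-f(\sigma)$. By the spectral theorem, $\cE(f)\le\sup_{s\ge0}se^{-2st}\le1/t$.

Since $T^M$ reverses all spins, we have $\bar f(T^MI)=-\bar f(I)$. Therefore
\[
4\bar f(I)^2=\big(\bar f(I)-\bar f(T^MI)\big)^2\le M\sum_{j=0}^{M-1}\big(\bar f(T^jI)-\bar f(T^{j+1}I)\big)^2.
\]
Multiply by $\pi(I)$ and sum over regular $I$. Both $\pi$ and regularity are invariant under $T$, so Lemma~\ref{lemTranslate} gives
\[
\sum_{I\text{ regular}}\pi(I)\bar f(I)^2\le M^2\big(N^C/t+CN^{-6}\big).
\]
Finally, $\E[g(\sigma_0)g(\sigma_t)]=\sum_{I\text{ regular}}\pi(I)g(I)\bar f(I)$. The theorem follows from the Cauchy--Schwarz inequality and $M=N^2$.
\end{proof}

\section{Applications}

We now return to the plane and prove Theorems~\ref{thmMain} and~\ref{thmAuto}.

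\subsection{Mixing with plus boundary conditions}

We begin by defining the phase that the cylinder shows in the box $B$. For an interface $I=(\Gamma,w)$, let $\sigma^I$ be the configuration with left wall $w$ and contour set $\Gamma$. Call a site \emph{frozen} if it lies in a wall or is a corner of a square in $V(\Gamma)$, and \emph{free} otherwise. An edge with a free endpoint is not crossed by $\Gamma$. Hence $\sigma^I$ is constant on each connected set of free sites together with its neighbors.

If $I$ is regular and all sites of $B$ are free, let $g(I)\in\{-1,+1\}$ be the value of $\sigma^I$ on $B$. Otherwise let $g(I)=0$. This function satisfies the hypotheses of Theorem~\ref{thmSlide}.

\begin{lemma}\label{lemPhase}
We have $\pi(g=+1)=\pi(g=-1)=1/2-o(1)$. Moreover, the marginal of $\pi(\cdot\mid g=\pm1)$ on $\Lambda$ is within total variation distance $o(1)$ of $\nu^\pm$.
\end{lemma}

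\begin{proof}
For a regular interface, $\Gamma$ occupies an interval of at most $(N+1)R$ rows. So only $O(NR)$ of its $M$ translates freeze a site of $B$. Translation invariance and Lemma~\ref{lemRegular} give $\pi(g=0)=O(R/N)$. The first claim follows by spin-flip symmetry.

Now fix $I$ with $g(I)=+1$. The frozen sites are connected through the walls and through sides of squares in $V(\Gamma)$, and $I$ determines which of these edges have disagreeing spins. It follows that $\sigma$ has interface $I$ if and only if it agrees with $\sigma^I$ on all frozen sites. Thus $\pi(\cdot\mid I)$ is the Ising measure on the free sites with boundary condition $\sigma^I$.

Since $\Gamma$ joins column $0$ to column $N$, no cycle of free sites winds around the cylinder. The component of free sites containing $B$ can therefore be identified with a finite set $D\subset\Z^2$, and its spins have conditional law $\mu_D^+$.

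The measure $\mu_B^+$ dominates $\mu_D^+$. For $v\in\Lambda$ we have $B_L(v)\subseteq B$, so Lemma~\ref{lemScreen} gives
\[
\mu_D^+(\sigma(v))\ge\mu_{B_L(v)}^+(\sigma(v))-Ce^{-cL}\ge\mu_B^+(\sigma(v))-Ce^{-cL}.
\]
Under a monotone coupling, the two measures thus differ on $\Lambda$ with probability at most $CL^2e^{-cL}$. Averaging over $I$ proves the claim for $g=+1$, and the case $g=-1$ is symmetric.
\end{proof}

\begin{lemma}\label{lemSweep}
There is a constant $C$ such that, for $t\ge L^C$, the cylinder dynamics started from $\pi(\cdot\mid g=-1)$ has $g(\sigma_t)=+1$ with probability $1/2+o(1)$.
\end{lemma}

\begin{proof}
For the stationary chain and signs $a,b$, let $p_{ab}=\Pr(g(\sigma_0)=a,\ g(\sigma_t)=b)$. By symmetry, $p_{++}=p_{--}$ and $p_{+-}=p_{-+}$. The four probabilities sum to $1-o(1)$ by Lemma~\ref{lemPhase}. For $C$ large, Theorem~\ref{thmSlide} gives $p_{--}-p_{-+}=o(1)$. Hence $p_{-+}=1/4+o(1)$, and we divide by $\pi(g=-1)$.
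\end{proof}

We can now assemble the proof of the main theorem.

\thmMain*

\begin{proof}
First let $\Lambda\subseteq\{2L+1,\dots,3L\}^2$. Take $t=L^C$ with $C$ large enough for Lemmas~\ref{lemRelax} and~\ref{lemSweep}. We show, in three stages of length $t$, that
\begin{equation}\label{eqCoalesce}
\Pr(X_{3t}^-=X_{3t}^+)\ge1/2-o(1).
\end{equation}

\emph{Stage 1: reaching the minus phase.} Under the monotone coupling, $X^-$ lies above the restriction to $\Lambda$ of Glauber dynamics for $\mu_B^-$ started from all-minus. By Lemma~\ref{lemRelax}(a), the law of this restriction at time $t$ is within $o(1)$ of $\nu^-$. By Lemma~\ref{lemPhase}, we can therefore construct $\sigma_0\sim\pi(\cdot\mid g=-1)$, independent of the updates after time $t$, so that $X_t^-\ge\sigma_0|_\Lambda$ with probability $1-o(1)$.

\emph{Stage 2: the interface passes.} During $[t,2t]$, run the cylinder dynamics from $\sigma_0$, using the same clocks and uniform variables as $X^-$ at the sites of $\Lambda$. These sites follow the same monotone rule in both chains. Every spin off $\Lambda$ is $+1$ for $X^-$, so the order is preserved whatever the cylinder does off $\Lambda$. Hence $X_{2t}^-\ge\sigma_t|_\Lambda$ with probability $1-o(1)$.

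\emph{Stage 3: coalescence.} Let $q(\xi)=\Pr(X_t^\xi\ne X_t^+)$. Suppose that $X_{2t}^-\ge\xi$. Then $X_{2t}^-$ and $X_{2t}^+$ both lie between $\xi$ and the all-plus state, so they fail to meet by time $3t$ with probability at most $q(\xi)$. It follows that
\[
\Pr(X_{3t}^-=X_{3t}^+)\ge\Pr(g(\sigma_t)=+1)-\E\big[q(\sigma_t|_\Lambda);\ g(\sigma_t)=+1\big]-o(1).
\]
The first term is $1/2+o(1)$ by Lemma~\ref{lemSweep}. Since $\pi$ is stationary, the law of $\sigma_t$ is pointwise at most $\pi/\pi(g=-1)=\pi/\pi(g=+1)$. By Lemmas~\ref{lemPhase} and~\ref{lemRelax}(b), the second term is at most
\[
\pi\big(q(\sigma|_\Lambda)\mid g=+1\big)\le\nu^+(q)+o(1)=o(1).
\]
This proves~\eqref{eqCoalesce}.

There is thus a constant $L_0$ such that, for $L\geq L_0$, all initial states coalesce within any time interval of length $3t$ with probability at least $1/3$. Disjoint intervals are independent.

Now let $\Lambda$ be any set of $n$ sites, and take $L=\max\{n,L_0\}$. The chain runs independently on the connected components of $\Lambda$, and each component fits in a square of side $L$. After time $3kt$, the total variation distance from $\mu_\Lambda^+$ is therefore at most $n(2/3)^k$. Taking $k=O(\log(n/\eps))$ gives the theorem.
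\end{proof}

\subsection{Autocorrelations in the plus phase}\label{secAuto}

\thmAuto*

\begin{proof}
We may assume that $t$ is large. Let $m=\mu^+(\sigma(o))$, and let $h(\sigma)=\E[\sigma_t(o)\mid\sigma_0=\sigma]$ for the dynamics on $\Z^2$. From any initial state, this dynamics lies below the dynamics on $B_r(o)$ with plus boundary and all-plus start.

Let $C_0$ be the constant of Theorem~\ref{thmMain}, and take $r=\lfloor t^{1/(2C_0+1)}\rfloor$. At time $t$, the dynamics on $B_r(o)$ is within distance $\exp(-t/(2r+1)^{2C_0})\le e^{-cr}$ of equilibrium. Letting $S$ increase to $\Z^2$ in Lemma~\ref{lemScreen} gives $\mu^+_{B_r(o)}(\sigma(o))\le m+Ce^{-cr}$. Hence $h\le m+Ce^{-cr}$ everywhere.

By stationarity $\mu^+(h)=m$, so $\mu^+(|h-m|)\le2Ce^{-cr}$. Finally,
\[
\rho(t)=\mu^+\big(\sigma(o)(h-m)\big)\le2Ce^{-cr},
\]
which has the required form.
\end{proof}

\end{document}
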